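\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem*{TA}{Theorem A}

\begin{document}

\title[Cubic half-wave equation]{Exponential Growth of Sobolev Norms for
Solutions of the Cubic Half-Wave Equation on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the growth of Sobolev norms for the defocusing cubic half-wave
equation on the circle. We first write down a profile that concentrates at one
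point, on top of a plane wave, as time tends to infinity. We then find a
solution of the equation that differs from this profile by a remainder which is
almost one derivative smoother. The $H^s$ norm of this solution grows
exponentially for every $1/2<s<3/2$. In particular, the equation has unbounded
orbits in $H^1$, and no polynomial bound holds in that space.
\end{abstract}

\maketitle

\section{Introduction}

This work deals with the initial value problem (IVP) for the defocusing cubic
half-wave equation
\begin{equation}\label{hw}
\begin{cases}
i\p_tu=|D|u+|u|^2u,\qquad x\in\T=\R/2\pi\Z,\ t\in\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u$ is complex valued and $D=-i\p_x$.

The equation belongs to the family of one dimensional models of wave turbulence
considered by Majda, McLaughlin and Tabak \cite{MMT}. It also describes
continuum limits of lattices with long range interactions \cite{KLS}. It is
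Hamiltonian, and its flow preserves the mass, the momentum and the energy,
\[
\int_\T|u|^2,\qquad \int_\T\bar u\,Du,\qquad
\frac12\int_\T\bar u\,|D|u+\frac14\int_\T|u|^4 .
\]
These quantities control the $H^{1/2}$ norm. The Cauchy theory is due to
G\'erard and Grellier.

\begin{TA}[\cite{GG2}]
For $u_0\in H^{1/2}(\T)$ the IVP \eqref{hw} has a unique solution
$u\in C(\R;H^{1/2}(\T))$. If $u_0\in H^s(\T)$ with $s>1/2$, then
$u\in C(\R;H^s(\T))$.
\end{TA}

Since $H^s(\T)$ is an algebra for $s>1/2$, the solution at any fixed time
depends continuously on the datum in these spaces.

Our concern is whether the norms that are not controlled by the conservation
laws can be unbounded along an orbit. Bourgain \cite{B2} raised this question
for Hamiltonian equations on compact domains. For the cubic Schr\"odinger
equation on $\T^2$, growth by any prescribed finite factor was proved in
\cite{CKSTT} (see also \cite{GK}). Unbounded orbits have been found after
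modifying the dispersion or the nonlinearity \cite{B1,H}, on waveguides with one
unbounded direction \cite{HPTV,X2}, and for integrable models. Among the latter
are the cubic Szeg\H{o} equation \cite{GG1,GG3} and its perturbation
\begin{equation}\label{xu}
i\p_tv=\Pi(|v|^2v)+\alpha\,\widehat v(0),
\end{equation}
where $\Pi$ is the projection onto nonnegative frequencies. For $\alpha>0$, Xu
\cite{X1} found rational solutions of \eqref{xu} whose Sobolev norms grow
exponentially.

For the half-wave equation the known lower bounds concern a finite amount of
growth. G\'erard and Grellier \cite{GG2} approximated small solutions of
\eqref{hw} by the Szeg\H{o} flow. They obtained solutions of size $\varepsilon$
whose norm is multiplied by a power of $\log(1/\varepsilon)$. Pocovnicu \cite{P}
proved a result of the same type on the line. G\'erard, Lenzmann, Pocovnicu and
Rapha\"el \cite{GLPR} constructed two-solitons of the focusing equation on the
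line whose $H^1$ norm grows by a large factor and then saturates. In the other
direction, Thirouin \cite{T} bounded the higher norms of smooth solutions of
\eqref{hw} by $Ce^{Bt^2}$, and obtained polynomial bounds when $|D|$ is replaced
by $|D|^a$ with $a\in(2/3,1)\cup(1,2)$. To the best of our knowledge, it has
remained open whether \eqref{hw} has an unbounded orbit in $H^s(\T)$ for any
$s>1/2$. We show that it does.

It is convenient to work in a moving frame. Fix $0<\eta\le1$ and set
\begin{equation}\label{par}
\lambda=\sqrt{2-\eta^2},\qquad \omega=2+\eta^2=4-\lambda^2,\qquad
c=2\lambda\eta .
\end{equation}
The change of unknown
\begin{equation}\label{frame}
v(t,x)=e^{i(x+\omega t)}u(t,x+t)
\end{equation}
turns \eqref{hw} into
\begin{equation}\label{hwv}
i\p_tv=\cA v+F(v),\qquad F(v)=|v|^2v,
\end{equation}
where $\cA$ is the Fourier multiplier with symbol $|n-1|-(n-1)-\omega$, that is,
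\begin{equation}\label{symbol}
\cA e^{inx}=-\omega e^{inx}\quad(n\ge1),\qquad
\cA e^{inx}=(2|n|-\eta^2)e^{inx}\quad(n\le0).
\end{equation}
The constant $v=\eta$ is a solution. It corresponds to a plane wave of
\eqref{hw} travelling to the left. Our profile is
\begin{equation}\label{profile}
U(t,x)=\eta+i\lambda\Big(1+\frac{e^{ix}-\overline{p(t)}}{1-p(t)e^{ix}}\Big),
\qquad
p(t)=1-\frac{c\,(\lambda\eta-i\lambda^2)}{e^{ct}+2\lambda^2}.
\end{equation}
It is bounded, and it tends to $\eta$ away from $x=0$. Near that point it
concentrates at the scale $e^{-ct}$.

We can now state the main result. Norms are taken with respect to the measure
$dx/2\pi$.

\begin{theorem}\label{main}
Let $0<\eta\le1$. There exists
\[
u_0\in\bigcap_{s<3/2}H^s(\T),\qquad \|u_0\|_{L^2}=\eta,
\]
such that the global solution $u$ of the IVP \eqref{hw} satisfies
\begin{equation}\label{growth}
\lim_{t\to+\infty}e^{-(s-\frac12)ct}\,\|u(t)\|_{H^s}
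=\lambda\,c^{1-2s}\,\Gamma(2s+1)^{1/2},\qquad \tfrac12<s<\tfrac32 .
\end{equation}

Moreover, if $v$ is given by \eqref{frame}, then for $1/2\le s<3/2$,
\begin{equation}\label{smoothing}
\|v(t)-U(t)\|_{H^s}\le C_{\eta,s}\,t^3e^{-(\frac32-s)ct},\qquad t\ge1 .
\end{equation}
\end{theorem}

For instance, $\eta=1$ gives a solution with $\|u(t)\|_{H^1}\sim e^t/\sqrt2$.
The scaling of the equation yields the following consequence.

\begin{corollary}\label{cor}
Given $\varepsilon,K>0$, there is $u_0\in\bigcap_{s<3/2}H^s(\T)$ with
$\|u_0\|_{L^2}\le\varepsilon$ such that, for each $s\in(1/2,3/2)$, the solution
of \eqref{hw} satisfies $\|u(t)\|_{H^s}\ge e^{K(s-\frac12)t}$ for all large $t$.
\end{corollary}

\begin{remark}
Our estimate of the remainder stops at $s=3/2$, and we do not know whether the
datum can be taken in $C^\infty(\T)$. The construction also uses the defocusing
sign. We make no claim about the focusing equation.
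\end{remark}

The plan of the proof has a parallel in the theory of dispersive blow-up, begun by
Bona and Saut \cite{BS}, in the form given to it by Linares, Pastor and Drumond
Silva \cite{LPS} for the Zakharov--Kuznetsov equation. There one prescribes
singular states at a sequence of times and runs them backwards to obtain the
datum. One then proves that the Duhamel term is smoother than the explicit part
of the solution, so that it cannot cancel the singularities. Here the singular
time is $t=+\infty$. The profile $U$ is bounded in $H^{1/2}$ and in no higher
Sobolev space, while by \eqref{smoothing} the remainder tends to zero in $H^s$
for all $s<3/2$.

Two points require new arguments. First, the linear group preserves every $H^s$
norm, so the explicit part must be nonlinear. If the negative frequencies are
discarded in \eqref{hwv}, one obtains \eqref{xu} with $\alpha=2$, up to a phase
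factor. The profile $U$ is modelled on the solutions of Xu \cite{X1}. Its
concentrated part moves to the right and is in resonance with the plane wave. It
loses its mass to that wave but keeps its momentum, and therefore it shrinks.
The discarded terms are not small in $H^{1/2}$. However, they force waves that
move to the left and cross the concentration point at once. As a result their
Duhamel integral gains one derivative (Lemma \ref{error}). This gain plays the
role that the smoothing effect of Kato type has in \cite{LPS}.

Second, the smoothing must hold on an infinite time interval, along a profile of
size one. A direct use of Gronwall's inequality loses too much. We expand the
remainder in powers of the M\"obius map that appears in \eqref{profile}. In this
basis the positive modes of the linearized equation solve a tridiagonal system
with constant coefficients. The modes of order at least three have a conserved
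quadratic form, up to forcing terms, and the first two modes grow at most
polynomially backwards in time. The quadratic form was suggested by the Lax pair
for Hankel operators of \cite{GG1,X1}, but no integrability is used in the
proof. The final compactness argument is of the kind introduced by Merle
\cite{M}.

Section \ref{prelim} fixes the notation and proves three elementary lemmas. The
singular profile is studied in Section \ref{sing}, and the smoothing estimate
for the remainder is proved in Section \ref{smooth}. Section \ref{end} contains
the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Notation and Preliminary Estimates}\label{prelim}

We write $a\lesssim b$, or $a=O(b)$, when $|a|\le Cb$ with $C$ depending only on
$\eta$ and $s$. Integrals over $\T$ are taken with respect to $dx/2\pi$, and
$\langle f,g\rangle=\int f\bar g$. We set $z=e^{ix}$ and
$f=\sum_n\widehat f(n)z^n$. The projections onto the frequencies $n\ge1$ and
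$n\le-1$ are $P_+$ and $P_-$. The norms we use are
\[
\|f\|_{H^s}^2=\sum_n(1+n^2)^s|\widehat f(n)|^2,\qquad
\|f\|_{\dot H^s}^2=\sum_{n\neq0}|n|^{2s}|\widehat f(n)|^2,
\]
\[
\|f\|_X=\|\widehat f\,\|_{\ell^1}+\|f\|_{H^{1/2}} .
\]
Clearly $\|f\|_{L^\infty}\le\|f\|_X$. By Young's inequality for convolutions,
\begin{equation}\label{prod}
\|fg\|_X\lesssim\|f\|_X\|g\|_X,\qquad
\|fg\|_{H^s}\lesssim\|f\|_X\|g\|_{H^s}+\|f\|_{H^s}\|g\|_X\quad(s\ge0).
\end{equation}

The first lemma is an inequality of Brezis--Gallou\"et type \cite{BG}.

\begin{lemma}\label{log}
For $0<\beta\le1/2$,
\[
\|f\|_X\lesssim|\log\beta|^{1/2}\|f\|_{H^{1/2}}+\beta\|f\|_{H^1}.
\]
\end{lemma}
\begin{proof}
Split $\sum|\widehat f(n)|$ at $|n|=\beta^{-2}$ and apply the Cauchy--Schwarz
inequality to each part.
\end{proof}

Next we consider multiplication by a function concentrated at scale $\beta$.

\begin{lemma}\label{comm}
Let $0<\beta\le1/2$ and $1\le s<3/2$. Suppose that
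$|\widehat a(k)|\lesssim\beta e^{-\beta|k|/4}$ for $k\ne0$. Then
\begin{equation}\label{comm1}
\big\||D|^s(af)-a|D|^sf\big\|_{L^2}\lesssim\beta^{\frac12-s}\|f\|_X
\end{equation}
and
\begin{equation}\label{comm2}
\Big|\int a\,\big(\overline{|D|^sP_+f}\big)^2\Big|
\lesssim\beta^{1-2s}\|f\|_X^2 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\big||j+k|^s-|j|^s\big|\lesssim|k|^s+|k||j|^{s-1}$. Let
$1/q_1=s-1/2$ and $1/q_2=2-s$. By Young's inequality, the left side of
\eqref{comm1} is at most a constant times
\[
\big\||k|^s\widehat a\big\|_{\ell^2}\|\widehat f\,\|_{\ell^1}
+\|k\,\widehat a\|_{\ell^{q_1}}\big\||j|^{s-1}\widehat f\,\big\|_{\ell^{q_2}} .
\]
Both norms of $\widehat a$ are $O(\beta^{1/2-s})$. By H\"older's inequality the
last factor is at most
$\|f\|_{H^{1/2}}^{2s-2}\|\widehat f\,\|_{\ell^1}^{3-2s}$. This proves
\eqref{comm1}. The left side of \eqref{comm2} is bounded by
\[
\sum_{j,k\ge1}|\widehat a(j+k)|\,j^sk^s|\widehat f(j)||\widehat f(k)|
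\lesssim\beta\Big(\sup_{j\ge1}j^se^{-\beta j/4}\Big)^2
\|\widehat f\,\|_{\ell^1}^2
\lesssim\beta^{1-2s}\|f\|_X^2 .\qedhere
\]
\end{proof}

\subsection{M\"obius coordinates}
For $|p|<1$ the map $\zeta=(z-\bar p)/(1-pz)$ is a conformal automorphism of the
unit disc. Hence every $f\in C^\infty(\T)$ has a unique expansion
$f=\sum_{n\in\Z}f_n\zeta^n$ with rapidly decreasing coefficients.

\begin{lemma}\label{mobius}
With this notation,
\begin{equation}\label{dirichlet}
\sum_{n\ge1}n|f_n|^2=\|P_+f\|_{\dot H^{1/2}}^2,\qquad
\sum_{n\ge1}n|f_{-n}|^2=\|P_-f\|_{\dot H^{1/2}}^2,
\end{equation}
and
\begin{equation}\label{mean}
\widehat f(0)=f_0+\sum_{n\ge1}\big(f_n(-\bar p)^n+f_{-n}(-p)^n\big).
\end{equation}
\end{lemma}
\begin{proof}
The harmonic extension of $f$ to the disc is a holomorphic function plus an
antiholomorphic one, and this splitting is unique up to constants. Thus $P_+f$
and $\sum_{n\ge1}f_n\zeta^n$ differ by a constant. The first identity in
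\eqref{dirichlet} is now the conformal invariance of the Dirichlet integral. The
second follows by conjugation. To get \eqref{mean}, evaluate the harmonic
extension at $z=0$, where $\zeta=-\bar p$.
\end{proof}

\section{Explicit singularities}\label{sing}

In this section we show that the profile \eqref{profile}, after a smoother
correction, solves \eqref{hwv} up to an exponentially small error. Let
\begin{equation}\label{const}
A=\eta+i\lambda,\qquad W=i\lambda,\qquad
m=W\bar A=\lambda^2+i\lambda\eta,\qquad \mu=-im .
\end{equation}
Then $|A|^2=2$, $2\re\mu=c$, $\im\mu=-\lambda^2$ and $|\mu|^2=2\lambda^2$. We
have $p=1-\mu\tau$ with $\tau=c/(e^{ct}+2\lambda^2)$. Therefore
\begin{equation}\label{beta}
\beta(t):=1-|p(t)|^2=c\tau-2\lambda^2\tau^2
=\frac{c^2e^{ct}}{(e^{ct}+2\lambda^2)^2}=-\tau',\qquad p'=\mu\beta .
\end{equation}
In particular $0<\beta\le\eta^2/2\le1/2$, and $e^{ct}\beta(t)\to c^2$ as
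$t\to\infty$.

From now on $t\ge1$. Then $\beta$ is comparable to $e^{-ct}$,
$|\log\beta|\lesssim t$, and $|1-p|+|p'|+|\beta'|\lesssim\beta$. We shall often
use that, for fixed $k\ge0$, $\sigma>0$ and $0\le\gamma<\sigma c$,
\begin{equation}\label{int}
\sup_{t'\ge t}\,(t')^k\beta(t')^\sigma
+\int_t^\infty(1+t'-t)^3e^{\gamma(t'-t)}(t')^k\beta(t')^\sigma\,dt'
\lesssim t^k\beta(t)^\sigma .
\end{equation}

Define
\begin{equation}\label{zeta}
\zeta=\frac{z-\bar p}{1-pz},\qquad
q=\zeta+\bar p=\frac{\beta z}{1-pz}=\beta\sum_{n\ge1}p^{n-1}z^n ,
\end{equation}
so that
\[
U=A+W\zeta=\eta+W(q+1-\bar p).
\]
Since $1/(1-pz)=(1+p\zeta)/\beta$ and $z/(1-pz)=(\zeta+\bar p)/\beta$, it
follows from \eqref{beta} that
$\p_t\zeta=-\bar\mu(1+p\zeta)+\mu\zeta(\zeta+\bar p)$. Moreover
$\mu\bar p-\bar\mu p=2i\im\mu=-2i\lambda^2$. Hence
\begin{equation}\label{dzeta}
i\p_t\zeta=\bar m+2\lambda^2\zeta+m\zeta^2 .
\end{equation}
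The coefficients in \eqref{dzeta} do not depend on time. On $\T$ we have
$\bar\zeta=\zeta^{-1}$, and so
\begin{equation}\label{squares}
|U|^2=2+\lambda^2+m\zeta+\bar m\bar\zeta,\qquad
U^2=A^2-2\bar m\zeta-\lambda^2\zeta^2 .
\end{equation}

\begin{lemma}\label{sizes}
For $t\ge1$ and $1/2\le s<3/2$,
\[
\|U\|_X+\|\p_tU\|_X\lesssim1,\qquad
\|U\|_{H^s}\lesssim\beta^{\frac12-s},\qquad
\|U-\eta\|_{L^2}\lesssim\beta^{1/2}.
\]
The functions $a=|U|^2$ and $a=U^2$ satisfy the hypothesis of Lemma \ref{comm}.
\end{lemma}
\begin{proof}
We have $|p|^n\le e^{-\beta n/2}$ and $|p|^2\ge1/2$. By \eqref{zeta},
$\|\widehat q\,\|_{\ell^1}\le2$, $\|q\|_{L^2}^2=\beta$ and
$\|q\|_{H^s}\lesssim\beta^{1/2-s}$. Together with \eqref{prod} and
\eqref{dzeta}, this gives the three bounds. The last assertion follows from
\eqref{squares}, \eqref{zeta} and $q^2=\beta^2\sum_{n\ge2}(n-1)p^{n-2}z^n$.
\end{proof}

\begin{lemma}\label{residual}
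Let $\kappa=A^2\bar W$. Then
\[
i\p_tU-\cA U-F(U)=-\kappa\bar q+e_0,\qquad
e_0=2W(\bar p-1)+\kappa(p-1)=O(\beta).
\]
\end{lemma}
\begin{proof}
The function $U$ has no negative frequencies, and its mean is $A-W\bar p$. Using
\eqref{dzeta}, \eqref{symbol} and $W\bar m=\lambda^2A$, we find
\begin{align*}
i\p_tU&=\lambda^2A+2\lambda^2W\zeta+mW\zeta^2,\\
\cA U&=-\omega A-\omega W\zeta+2(A-W\bar p),\\
F(U)&=\kappa\bar\zeta+(2+2\lambda^2)A+(4+\lambda^2)W\zeta+mW\zeta^2 .
\end{align*}
The terms in $\zeta^2$ cancel. So do the terms in $\zeta$, because
$\omega=4-\lambda^2$. What remains is
\[
-2\lambda^2A+2W\bar p-\kappa\bar\zeta
=-\kappa\bar q-2\lambda^2A+2W\bar p+\kappa p .
\]
Finally, $\kappa=2\lambda^2\eta-i\lambda(\eta^2-\lambda^2)$ and
$\eta^2+\lambda^2=2$ give $2W+\kappa=2\lambda^2A$.
\end{proof}

The term $\kappa\bar q$ has size one in $H^{1/2}$. But it has only negative
frequencies, and there $\cA$ is elliptic of order one. We remove it by setting
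\begin{equation}\label{corrector}
h=-\kappa\,\cA^{-1}\bar q
=-\kappa\beta\sum_{n\ge1}\frac{\bar p^{\,n-1}}{2n-\eta^2}\,z^{-n},
\qquad V=U+h .
\end{equation}

\begin{lemma}\label{error}
Let $e=i\p_tV-\cA V-F(V)$. For $t\ge1$ and $1/2\le s<3/2$,
\[
\|h\|_X+\|e\|_X\lesssim t\beta,\qquad
\|h\|_{H^s}+\|e\|_{H^s}\lesssim t\beta^{\frac32-s}.
\]
\end{lemma}
\begin{proof}
Since $|p'|+|\beta'|\lesssim\beta$, the coefficients of $z^{-n}$ in $h$ and in
$\p_th$ are $O(\beta n^{-1}e^{-\beta n/4})$. Summing in $n$ gives both bounds
for $h$ and for $\p_th$. By Lemma \ref{residual},
\[
e=e_0+i\p_th-\big(F(U+h)-F(U)\big).
\]
The bounds for $e$ now follow from \eqref{prod} and Lemma \ref{sizes}.
\end{proof}

\section{Proof of nonlinear smoothing}\label{smooth}

For $T>1$ let $v_T$ be the solution of \eqref{hwv} with $v_T(T)=V(T)$. By
Theorem A it is global and smooth. The purpose of this section is the following
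estimate, which is uniform in $T$.

\begin{proposition}\label{prop}
For each $s\in[1,3/2)$ there is $t_s\ge1$, depending only on $\eta$ and $s$,
such that for $t_s\le t\le T$,
\[
\|v_T(t)-V(t)\|_{H^{1/2}}\lesssim t^2\beta(t),\qquad
\|v_T(t)-V(t)\|_{H^s}\lesssim t^3\beta(t)^{\frac32-s}.
\]
\end{proposition}

Set $r=v_T-V$. Then $r(T)=0$ and
\begin{equation}\label{eqr}
i\p_tr=\cA r+\cN r+G,\qquad \cN r=2|U|^2r+U^2\bar r,
\end{equation}
where
\[
G=F(V+r)-F(V)-\cN r-e .
\]
Thus $G+e$ is a sum of products of three factors taken from $U,h,r$ and their
conjugates. Each product contains one factor $r$ or $\bar r$, and a second
factor among $r,\bar r,h,\bar h$.

We argue by continuity. Assume that on an interval $[T_*,T]$, with $T_*\ge1$,
\begin{equation}\label{boot}
\|r(t)\|_{H^{1/2}}\le\beta(t)^{3/4},\qquad \|r(t)\|_{H^1}\le1 .
\end{equation}
All the estimates below are for $t\in[T_*,T]$, with constants independent of
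$T_*$ and $T$. Lemma \ref{log} gives
\begin{equation}\label{rX}
\|r\|_X\lesssim t^{1/2}\|r\|_{H^{1/2}}+\beta\lesssim t^{1/2}\beta^{3/4}.
\end{equation}
Hence, by \eqref{prod} and Lemmas \ref{sizes} and \ref{error},
\begin{equation}\label{GX}
\|G\|_X\lesssim\big(\|r\|_X+\|h\|_X\big)\|r\|_X+\|e\|_X\lesssim t\beta .
\end{equation}

\subsection{Estimate for $\|r\|_{L^2}$}
From \eqref{eqr},
\[
\frac d{dt}\|r\|_{L^2}^2=2\im\int U^2\bar r^2+2\im\langle G,r\rangle .
\]
By Lemma \ref{sizes} and \eqref{rX},
\[
\|(U^2-\eta^2)\bar r\|_{L^2}\lesssim\beta^{1/2}\|r\|_X\lesssim t\beta .
\]
Therefore
\[
\Big|\frac d{dt}\|r\|_{L^2}^2\Big|
\le2\eta^2\|r\|_{L^2}^2+Ct\beta\,\|r\|_{L^2}.
\]
Since $\eta\le1\le\lambda$, we have $\eta^2<c$. Gronwall's inequality from the
time $T$ and \eqref{int} then give
\begin{equation}\label{L2}
\|r(t)\|_{L^2}\lesssim\int_t^Te^{\eta^2(t'-t)}\,t'\beta(t')\,dt'
\lesssim t\beta .
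\end{equation}

\subsection{Estimate for the negative frequencies}
The operators $\cA$ and $\cN$ are symmetric for the real inner product
$\re\langle\cdot,\cdot\rangle$. Let $E=\re\langle(\cA+\cN)r,r\rangle$. By
\eqref{symbol},
\[
E=2\|P_-r\|_{\dot H^{1/2}}^2+O(\|r\|_{L^2}^2).
\]
Using \eqref{eqr} and $\|\p_tU\|_{L^\infty}\lesssim1$, we obtain
\[
E'=-2\im\langle(\cA+\cN)r,G\rangle+O(\|r\|_{L^2}^2).
\]
The symbol of $\cA$ is bounded for $n\ge0$. Hence \eqref{GX} and \eqref{L2} give
\[
|E'|\lesssim t\beta\,\|P_-r\|_{\dot H^{1/2}}+t^2\beta^2 .
\]
Let $Y(t)=\sup_{[t,T]}\|P_-r\|_{\dot H^{1/2}}$. Integrating from $T$ and using
\eqref{int}, we get $Y^2\lesssim t\beta\,Y+t^2\beta^2$. Thus
\begin{equation}\label{neg}
\|P_-r(t)\|_{\dot H^{1/2}}\lesssim t\beta .
\end{equation}

\subsection{Estimate for the positive frequencies}
We expand $r$ and $G$ in the moving M\"obius coordinate \eqref{zeta}:
\[
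r=\sum_{n\in\Z}\rho_n(t)\zeta^n,\qquad G=\sum_{n\in\Z}G_n(t)\zeta^n .
\]
Both functions are smooth in $(t,x)$, so the series and their derivatives
converge rapidly. By \eqref{dirichlet}, \eqref{GX} and \eqref{neg},
\begin{equation}\label{forcing}
\sum_{n\ge1}n|\rho_{-n}|^2+\sum_{n\ge1}n|G_n|^2\lesssim t^2\beta^2 .
\end{equation}

Let $n\ge1$. We compare the coefficients of $\zeta^n$ in \eqref{eqr}. By
\eqref{dzeta}, the coefficient in $i\p_tr$ is
\[
i\rho_n'+(n+1)\bar m\rho_{n+1}+2\lambda^2n\rho_n+(n-1)m\rho_{n-1}.
\]
Since $P_+(\cA+\omega)r=0$, \eqref{dirichlet} shows that the coefficient in
$\cA r$ is $-\omega\rho_n$. The coefficient in $\cN r$ is read off from
\eqref{squares}. As $2(2+\lambda^2)-\omega=3\lambda^2$, we arrive at
\begin{equation}\label{jacobi}
\begin{split}
i\rho_n'={}&-(n-1)\bar m\rho_{n+1}-(n-3)m\rho_{n-1}+(3-2n)\lambda^2\rho_n\\
&+A^2\bar\rho_{-n}-2\bar m\bar\rho_{1-n}-\lambda^2\bar\rho_{2-n}+G_n,
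\qquad n\ge1 .
\end{split}
\end{equation}

\medskip
\noindent\emph{The modes $n\ge3$.} Let $I=\sum_{n\ge3}(n-2)|\rho_n|^2$, so that
\[
I'=2\im\sum_{n\ge3}(n-2)\bar\rho_n\,(i\rho_n').
\]
The equation for $\rho_3$ does not contain $\rho_2$. The first line of
\eqref{jacobi} therefore contributes to this sum the quantity
\[
-2\sum_{n\ge3}(n-1)(n-2)\re(\bar m\rho_{n+1}\bar\rho_n)
+\lambda^2\sum_{n\ge3}(n-2)(3-2n)|\rho_n|^2,
\]
which is real. For $n\ge3$, the second line of \eqref{jacobi} contains only
$G_n$ and coefficients $\rho_{-j}$ with $j\ge n-2\ge1$. By \eqref{forcing} and
the Cauchy--Schwarz inequality, $|I'|\lesssim t\beta\,I^{1/2}$. Since $I(T)=0$,
\begin{equation}\label{high}
\sum_{n\ge3}n|\rho_n|^2\le3I\lesssim t^2\beta^2 .
\end{equation}

\medskip
\noindent\emph{The modes $n=1,2$.} We first eliminate $\rho_0$. We have
$\sum_{n\ge1}|p|^{2n}/n=|\log\beta|\lesssim t$. Hence \eqref{mean},
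\eqref{forcing} and \eqref{high} give
\[
\widehat r(0)=\rho_0-\bar p\rho_1+\bar p^{\,2}\rho_2+O(t^{3/2}\beta).
\]
Now $\widehat r(0)=O(t\beta)$ by \eqref{L2} and $1-p=O(\beta)$. Also
$|\rho_1|+|\rho_2|\lesssim1$ by \eqref{boot} and \eqref{dirichlet}. Thus
\begin{equation}\label{rho0}
\rho_0=\rho_1-\rho_2+O(t^2\beta).
\end{equation}
By \eqref{forcing} and \eqref{high}, the first two equations in \eqref{jacobi}
read
\begin{align*}
i\rho_1'&=2(m\rho_0-\bar m\bar\rho_0)+\lambda^2(\rho_1-\bar\rho_1)+O(t\beta),\\
i\rho_2'&=m\rho_1-\lambda^2\rho_2-\lambda^2\bar\rho_0+O(t\beta).
\end{align*}
Write $\rho_j=a_j+ib_j$ with $a_j,b_j$ real. Inserting \eqref{rho0} and
$m=\lambda^2+i\lambda\eta$, we obtain
\begin{equation}\label{ode}
\begin{aligned}
a_1'&=4\lambda\eta(a_1-a_2)+\lambda^2(6b_1-4b_2)+O(t^2\beta),
&\quad b_1'&=O(t^2\beta),\\
a_2'&=\lambda\eta\,a_1+2\lambda^2(b_1-b_2)+O(t^2\beta),
& b_2'&=\lambda\eta\,b_1+O(t^2\beta).
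\end{aligned}
\end{equation}
The matrix $B$ of this system is constant and block triangular. Its diagonal
blocks are
\[
\lambda\eta\begin{pmatrix}4&-4\\1&0\end{pmatrix}
\qquad\text{and}\qquad
\lambda\eta\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
Its eigenvalues are therefore $c,c,0,0$, and
$\|e^{-\sigma B}\|\lesssim(1+\sigma)^3$ for $\sigma\ge0$. Since
$\rho_1(T)=\rho_2(T)=0$, Duhamel's formula and \eqref{int} give
\begin{equation}\label{low}
|\rho_1|+|\rho_2|\lesssim t^2\beta .
\end{equation}

\medskip
Combining \eqref{L2}, \eqref{neg}, \eqref{high} and \eqref{low} with
\eqref{dirichlet}, and then using the first inequality in \eqref{rX}, we
conclude that
\begin{equation}\label{half}
\|r\|_{H^{1/2}}\lesssim t^2\beta,\qquad \|r\|_X\lesssim t^3\beta .
\end{equation}

\subsection{Estimate for $\||D|^sr\|_{L^2}$}
Let $1\le s<3/2$, $g=|D|^sr$ and $g_\pm=P_\pm g$. Then $g=g_++g_-$ and
\begin{equation}\label{eqg}
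i\p_tg=\cA g+\cN g+R,\qquad R=|D|^s\cN r-\cN|D|^sr+|D|^sG .
\end{equation}
By \eqref{prod} and the form of $G$,
\[
\|G\|_{H^s}\lesssim\|e\|_{H^s}+\|h\|_{H^s}\|r\|_X
+\big(\|r\|_X+\|h\|_X\big)\big(\|r\|_{H^s}+\|U\|_{H^s}\|r\|_X\big).
\]
The commutator in $R$ is controlled by \eqref{comm1}. With \eqref{half} and
Lemmas \ref{sizes} and \ref{error}, this gives
\begin{equation}\label{R}
\|R\|_{L^2}\lesssim t^3\beta^{\frac32-s}+t^3\beta\,\|g\|_{L^2}.
\end{equation}
The function $U^2$ has no negative frequencies, so $\int U^2\bar g_-^2=0$. Hence
\begin{equation}\label{dg}
\frac d{dt}\|g\|_{L^2}^2
=2\im\int U^2\bar g_+^2+4\im\int U^2\bar g_+\bar g_-+2\im\langle R,g\rangle .
\end{equation}
By \eqref{comm2} and \eqref{half}, the first term is $O(t^6\beta^{3-2s})$.

The second term couples waves that move in opposite directions. We integrate it
by parts in time, which again gains one derivative. Let $y=\cA^{-1}g_-$. From
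\eqref{eqr},
\[
i\p_ty-g_-=\cA^{-1}|D|^sP_-(\cN r+G).
\]
The operator $\cA^{-1}|D|^sP_-$ has order $s-1<1/2$. Hence \eqref{prod},
\eqref{GX} and \eqref{half} yield
\begin{equation}\label{y}
\|y\|_{L^2}+\|i\p_ty-g_-\|_{L^2}\lesssim\|r\|_X+\|G\|_X\lesssim t^3\beta .
\end{equation}
It follows that
\[
4\im\int U^2\bar g_+\bar g_-
=-4\re\int U^2\bar g_+\,\p_t\bar y+O\big(t^3\beta\|g\|_{L^2}\big).
\]
Since $\cA g_+=-\omega g_+$, equation \eqref{eqg} gives
$\|\p_tg_+\|_{L^2}\lesssim\|g\|_{L^2}+\|R\|_{L^2}$. Define
\[
\mathcal E=\|g\|_{L^2}^2+4\re\int U^2\bar g_+\bar y
=\|g\|_{L^2}^2+O\big(t^3\beta\|g\|_{L^2}\big).
\]
From \eqref{R}, \eqref{dg}, \eqref{y} and $\|\p_tU\|_{L^\infty}\lesssim1$, we
obtain
\[
|\mathcal E'|\lesssim t^6\beta^{3-2s}+t^3\beta^{\frac32-s}\|g\|_{L^2}
+t^3\beta\,\|g\|_{L^2}^2 .
\]
Let $Z(t)=\sup_{[t,T]}\|g\|_{L^2}$. We integrate from $T$ and use \eqref{int},
which applies because $s<3/2$. The result is
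\[
Z^2\lesssim t^6\beta^{3-2s}+t^3\beta^{\frac32-s}Z+t^3\beta Z^2 .
\]
The last term can be absorbed once $t$ exceeds a constant depending only on
$\eta$ and $s$. For such $t$ we conclude, recalling \eqref{L2}, that
\begin{equation}\label{Hs}
\|r(t)\|_{H^s}\lesssim t^3\beta^{\frac32-s}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop}]
By \eqref{half} and by \eqref{Hs} with $s=1$, there is $t_1$, depending only on
$\eta$, with the following property. If \eqref{boot} holds on $[T_*,T]$ and
$T_*\ge t_1$, then it holds there with both right sides divided by $2$. Since
$r(T)=0$ and $r$ is continuous in $H^1$, \eqref{boot} holds on all of $[t_1,T]$.
The proposition now follows from \eqref{half} and \eqref{Hs}, with a suitable
$t_s\ge t_1$.
\end{proof}

\section{Proof of the main results}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prop}, the family $v_T(t_1)$, $T>t_1$, is bounded in
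$H^1(\T)$. Choose $T_j\to\infty$ such that $v_{T_j}(t_1)$ converges in
$H^{3/4}(\T)$. Let $v$ be the global solution of \eqref{hwv} whose value at
$t_1$ is the limit. By continuous dependence, $v_{T_j}(t)\to v(t)$ in
$H^{3/4}(\T)$ for every $t$.

Sobolev norms are lower semicontinuous under this convergence. So for
$1\le s<3/2$ and $t\ge t_s$, the bounds of Proposition \ref{prop} hold with $v$
in place of $v_T$. In particular $v(t_s)\in H^s$, and Theorem A gives
$v\in C(\R;H^s)$ for every $s<3/2$. Adding the bound for $h$ from Lemma
\ref{error}, we obtain \eqref{smoothing} for $s=1/2$ and for $1\le s<3/2$.
Interpolation gives the remaining values of $s$.

Let $u$ be the solution of \eqref{hw} that corresponds to $v$ through
\eqref{frame}, and let $u_0=u(0)$. By \eqref{smoothing} and Lemma \ref{sizes},
$v(t)\to\eta$ in $L^2$. Conservation of mass then gives $\|u_0\|_{L^2}=\eta$.

Finally, let $1/2<s<3/2$. By \eqref{frame} and \eqref{smoothing},
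\[
\|u(t)\|_{H^s}=\|\bar zv(t)\|_{H^s}=\|\bar zU(t)\|_{H^s}+o(1)
=\lambda\|\bar zq(t)\|_{H^s}+O(1)
\]
as $t\to\infty$. From \eqref{zeta},
\[
\|\bar zq\|_{H^s}^2=\beta^2\sum_{n\ge0}(1+n^2)^s(1-\beta)^n
=\big(\Gamma(2s+1)+o(1)\big)\beta^{1-2s}.
\]
Since $e^{ct}\beta(t)\to c^2$, this proves \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $N$ be a positive integer, and let $u$ be the solution of Theorem \ref{main}
with $\eta=N^{-3/4}$. Then $u_N(t,x)=N^{1/2}u(Nt,Nx)$ solves the equation in
\eqref{hw} on $\T$. It satisfies $\|u_N(0)\|_{L^2}=N^{-1/4}$ and
$\|u_N(t)\|_{H^s}\ge\|u(Nt)\|_{H^s}$. Since $Nc\ge2N^{1/4}$, the claim follows
from \eqref{growth} when $N$ is large.
\end{proof}

\end{document}
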